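\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amssymb,hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sz}[1]{\langle #1\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\typ}{typ}
\DeclareMathOperator{\opp}{opp}
\DeclareMathOperator{\ray}{ray}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title[On the distortion dimension of lattices]{On the distortion dimension of twin building lattices and $\cS$-arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

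\begin{abstract}
Caprace and R\'emy proved that twin building lattices are undistorted. We extend this to every irreducible lattice in a product of two compactly generated groups, one of which acts with a spectral gap. We then treat fillings of all dimensions. A twin building lattice of irreducible type is undistorted exactly up to dimension $2d-1$ if its buildings are Euclidean of dimension $d$, and exactly up to dimension $1$ otherwise. The same argument shows that $\cS$-arithmetic groups over all global fields are homologically undistorted below the rank, as conjectured by Bux and Wortman, and satisfy a quadratic isoperimetric inequality in rank at least three.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Distortion}
Let $\Gamma$ be a lattice in a compactly generated locally compact group $G$. We call $\Gamma$ \textbf{undistorted} if it is finitely generated and quasi-isometrically embedded in $G$. Lubotzky, Mozes and Raghunathan \cite{LMR} proved this for irreducible lattices in higher-rank semisimple groups. Caprace and R\'emy \cite[Theorem~1.1]{CR} proved it for \textbf{twin building lattices}. These are the groups with a root group datum which are irreducible lattices in a product $G_+\times G_-$, where $G_\pm$ acts strongly transitively on the half $X_\pm$ of the associated twin building. Here \textbf{irreducible} means that both projections are dense.

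The first proof depends on arithmeticity and the second on the twinning. Our first result replaces the twinning, and the buildings themselves, by a spectral condition. Suppose that $G=G_1\times\dots\times G_n$ and that compact subgroups $K_j<G_j$ are given. We say that $G_i$ has a \textbf{spectral gap} if it has no almost invariant vectors in the space of $\prod_{j\neq i}K_j$-invariant functions of mean zero in $L^2(\Gamma\backslash G)$.

\begin{thm}\label{thm:product}
Let $G_1,G_2$ be compactly generated locally compact groups, and let $\Gamma<G_1\times G_2$ be a lattice with dense projection to $G_1$. If $G_1$ has a spectral gap for some compact subgroup $K_2<G_2$, then $\Gamma$ is finitely generated and undistorted.

The hypotheses hold for every twin building lattice, and for every irreducible lattice if $G_1$ has property $\mathrm{(T)}$.
\end{thm}

We do not know whether the spectral gap can be dispensed with for irreducible lattices in general.

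\subsection{Distortion in higher dimensions}
Non-distortion compares paths in $\Gamma$ with paths in $G$. One can compare chains of any dimension in the same way. Let $G$ act isometrically on a geodesic space $X$, so that the orbit map of a point $o$ is a quasi-isometry, and put $Y=\Gamma.o$. A \textbf{$k$-chain} in $X$ is a finite integral combination $\beta=\sum n_\sigma\sigma$ of oriented $(k+1)$-element subsets of $X$. Its \textbf{mass} is $|\beta|=\sum|n_\sigma|$. It is \textbf{$D$-small} if all its simplices have diameter at most $D$.

We say that $Y$, or $\Gamma$, is \textbf{undistorted up to dimension $m$} if for all $1\leqslant k\leqslant m$ and all $D$ there are $D',C$ with the following property. Whenever $\beta$ is a $D$-small $k$-chain in $X$ whose boundary lies in $Y$, there is a $D'$-small $k$-chain $\beta'$ in $Y$ with
$$\partial\beta'=\partial\beta\qquad\text{and}\qquad|\beta'|\leqslant C|\beta|.$$
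This does not depend on $(X,o)$, and for $m=1$ it says that $\Gamma$ is undistorted. The supremum of such $m$ is the \textbf{distortion dimension} of $\Gamma$. The theorem of Caprace and R\'emy states that twin building lattices have distortion dimension at least $1$. We compute the exact value.

\begin{thm}\label{thm:twin}
Let $\Gamma$ be a twin building lattice whose Weyl group $W$ is infinite and irreducible.
\begin{enumerate}
\item If $W$ is affine and $X_\pm$ have dimension $d$, then $\Gamma$ has distortion dimension $2d-1$.
\item If $W$ is not affine, then $\Gamma$ has distortion dimension $1$. If moreover $\Gamma$ is finitely presented, its Dehn function is at least cubic.
\end{enumerate}
\end{thm}

The obstruction in (ii) is not a lack of finiteness properties: many of these groups are finitely presented \cite{AM}, and some have higher finiteness properties \cite{Mar}.

\subsection{Arithmetic groups and isoperimetric inequalities}
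The lower bound in Theorem~\ref{thm:twin}(i) is a case of the next statement. Consider $G=G_1\times\dots\times G_n$, where each factor is of one of two kinds.
\begin{itemize}
\item[(L)] $G_i$ is a connected non-compact simple Lie group with finite centre, $K_i$ is a maximal compact subgroup and $X_i=G_i/K_i$.
\item[(B)] $G_i$ acts strongly transitively on an irreducible Euclidean building $X_i$, and $K_i$ is the stabilizer of a chamber.
\end{itemize}
The \textbf{rank} $r$ is the maximal dimension of a flat in $X=\prod X_i$.

\begin{thm}\label{thm:rank}
Let $\Gamma$ be a lattice in such a group $G$. If every factor has a spectral gap, then $\Gamma$ is undistorted up to dimension $r-1$. If $r\geqslant3$, then $\Gamma$ is finitely presented and its Dehn function is at most quadratic.
\end{thm}

\begin{cor}\label{cor:arith}
Let $\mathbf G$ be a simply connected, absolutely almost simple, isotropic group over a global field $\KK$. Let $\cS$ be a non-empty finite set of places containing the Archimedean ones, and let $r=\sum_{v\in\cS}\operatorname{rank}_{\KK_v}\mathbf G$. Then the conclusions of Theorem~\ref{thm:rank} hold for $\mathbf G(\mathcal O_\cS)<\prod_{v\in\cS}\mathbf G(\KK_v)$. In positive characteristic the distortion dimension is exactly $r-1$.
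\end{cor}

For instance, a quadratic isoperimetric inequality holds in $\SL_n(\mathbf F_q[t,t^{-1}])$ and $\SL_n(\mathbf Z[1/p])$ for $n\geqslant3$, and in $\SL_n(\mathbf F_q[t])$ for $n\geqslant4$. More generally, the lattices in Theorem~\ref{thm:rank} inherit the Euclidean isoperimetric inequalities of $X$ \cite{We}: for $2\leqslant k<r$, a small $(k-1)$-cycle of mass $v$ bounds a small chain of mass $O(v^{k/(k-1)})$.

Non-distortion below the rank was conjectured by Bux and Wortman \cite{BW}, after Thurston and Gromov. Leuzinger and Young \cite{LY} proved it, in homological form, for lattices in semisimple Lie groups. In the presence of buildings, Young \cite{Yo} treated certain groups of $\KK$-rank one, and Bestvina, Eskin and Wortman \cite{BEW} obtained polynomial bounds for $k<|\cS|$. Recently Sauer and Weis \cite{SW}, who record the $\cS$-arithmetic case as open, obtained further polynomial bounds. For $\SL_n(\mathbf Z[1/p])$ their range is $k\leqslant n-2$, while Corollary~\ref{cor:arith} gives Euclidean bounds for $k\leqslant 2n-3$. In positive characteristic the corollary also implies the finiteness property $F_{r-1}$, due to Bux, K\"ohl and Witzel \cite{BKW}; we do not use their theorem. Two parts of the original conjecture are not addressed here: fillings by manifolds of prescribed topological type, apart from the bound on the Dehn function, and distortion in dimension $r$ over number fields.

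\medskip
The idea of filling by random pieces of flats, assembled in the spherical building at infinity, is due to Leuzinger and Young \cite{LY}. They return to the lattice by a retraction coming from reduction theory, which does not exist in positive characteristic. We use instead an iteration in which the part of a filling lying far from the lattice shrinks geometrically. The passage through Nagata dimension follows \cite{LS,Yo}. The random rounding in \S\ref{ss:round} is a form of the Federer--Fleming deformation, using random partitions as in \cite{CKR,LN}. The first step in the proof of Theorem~\ref{thm:product} is an abstract version of the gallery lifting of \cite{CR}.

\medskip
Section~\ref{sec:random} gives a metric criterion for non-distortion. Section~\ref{sec:product} verifies it in dimension one for products, and Section~\ref{sec:rank} verifies it below the rank. Section~\ref{sec:nonaffine} deals with non-affine Weyl groups. An appendix records a consequence for integrability.

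Locally compact groups are second countable. Buildings are thick, locally finite and of finite rank, and the actions of $G_\pm$ and $G_i$ on them are proper and type-preserving. (Buildings at infinity are of course not locally finite.) Our references for buildings and non-positive curvature are \cite{AB,BH}. The letters $C$ and $\eps$ denote positive constants which may change from line to line.

\section{From random simplices to fillings in the lattice}\label{sec:random}

In this section $X$ is a geodesic space of \textbf{bounded geometry}: there is $s>0$ such that, for each radius, the $s$-separated subsets of balls of that radius have bounded cardinality. Let $Y\subset X$ be non-empty and meet each ball in a finite set. We call $h=d(\cdot,Y)$ the \textbf{height}. Let $\Delta(Y)$ be the complex of all finite subsets of $Y$, each simplex carrying its standard Euclidean metric. For a finite set $\sigma\subset X$ and a chain $\beta=\sum n_\sigma\sigma$, put
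$$\sz\sigma=1+\diam\sigma,\qquad\|\beta\|_N=\sum|n_\sigma|\sz\sigma^N.$$
A simplex with a repeated vertex is zero as a chain, so that every map between sets induces a chain map.

We say that $(X,Y)$ \textbf{admits random $m$-simplices} if there are $C,\delta>0$ and a random map $F$ from the $m$-skeleton of $\Delta(Y)$ to $X$ such that:
\begin{itemize}
\item[(R1)] $F(y)=y$ for all $y\in Y$, and $F$ is $C\sz\sigma$-Lipschitz on each simplex $\sigma$;
\item[(R2)] $\EE\, e^{\delta h(F(p))}\leqslant C$ for each point $p$.
\end{itemize}

The space $X$ has \textbf{finite Nagata dimension} if there are $c,n$ such that, for every $s>0$, it has a cover by sets of diameter at most $cs$ in which every set of diameter at most $s$ meets at most $n$ members.

\begin{prop}\label{prop:criterion}
Suppose that $(X,Y)$ admits random $m$-simplices, with $m\geqslant1$.
\begin{enumerate}
\item $Y$ is undistorted up to dimension $1$. If $X$ is proper and of finite Nagata dimension, then $Y$ is undistorted up to dimension $m$.
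\item If $m\geqslant2$, there are $D,T$ with the following property. Join the points of $Y$ at distance at most $D$ by edges, and attach discs along all loops of length at most $T$. The resulting complex is simply connected and satisfies a quadratic isoperimetric inequality.
\end{enumerate}
\end{prop}

\subsection{Random rounding}\label{ss:round}
Let $u_1,u_2,\dots:X\to[0,1]$ be functions such that at each point one of them equals $1$. Choose independent uniform variables $t_i\in[0,1)$, and define the \textbf{label} of $x$ to be $\iota(x)=\min\{i:u_i(x)>t_i\}$.

\begin{lem}\label{lem:round}
Let $A\subset X$ be finite. Suppose that at most $b$ of the $u_i$ are not identically zero on $A$, and that each has oscillation at most $\eta$ on $A$. Then $A$ receives at least $j+1$ labels with probability at most $(b\eta)^j$.
\end{lem}

\begin{proof}
If $i$ is a label of $A$ other than the largest one, then $\min_Au_i\leqslant t_i<\max_Au_i$. For $j$ given indices this has probability at most $\eta^j$, and there are at most $b^j$ choices of indices.
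\end{proof}

We first move a chain into $Y$, at the price of creating large simplices.

\begin{lem}\label{lem:whitney}
Assume that $k=1$, or that $X$ is proper and of finite Nagata dimension. If $\beta$ is a $D$-small $k$-chain in $X$ with boundary in $Y$, there is a chain $\beta_1$ in $Y$ with $\partial\beta_1=\partial\beta$ and $\|\beta_1\|_k\leqslant C|\beta|$. Here $C$ depends on $D$ and $k$, but not on $\beta$.
\end{lem}

\begin{proof}
If $k=1$, decompose $\beta$ into loops and paths with endpoints in $Y$. Discard the loops, and replace each path by a single edge.

In the other case put $\hat h=1+h$ and $s_j=2^j/(2c+1)$. For each $j\geqslant0$ take a cover at scale $s_j$, and keep the members $B$ which meet $\{2^j\leqslant\hat h<2^{j+1}\}$. For each of them set $u_B=\max\{0,1-2d(\cdot,B)/s_j\}$, and choose $y_B\in Y$ within $2^{j+1}$ of $B$. If $u_B(x)>0$, then
$$2^{j-1}<\hat h(x)<2^{j+2}\qquad\text{and}\qquad d(x,y_B)\leqslant C\hat h(x).$$
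Thus at most $3n$ of these functions are non-zero at any point. Since $X$ is separable, there are countably many of them; we enumerate them and take random labels. Put $\psi(x)=y_{\iota(x)}$ for $x\notin Y$, and $\psi(y)=y$ for $y\in Y$.

Let $\sigma$ be a $D$-small $k$-simplex and $x$ one of its vertices. Then $\sz{\psi\sigma}\leqslant C\hat h(x)$. Each $u_B$ has oscillation at most $C/\hat h(x)$ on $\sigma$. Hence $\psi$ is injective on $\sigma$ with probability at most $C\hat h(x)^{-k}$. Indeed, this follows from Lemma~\ref{lem:round} if $\sigma$ misses $Y$, and otherwise $\hat h(x)\leqslant1+D$. Therefore $\EE\|\psi\beta\|_k\leqslant C|\beta|$, while $\partial\psi\beta=\partial\beta$.
\end{proof}

Next we discretize $F$. From now on we assume that $(X,Y)$ admits random $m$-simplices.

\begin{lem}\label{lem:subdiv}
Let $L$ be a finite complex of dimension at most $m$ with a simplicial map to $\Delta(Y)$. For a simplex $\sigma$ of $L$, let $\bar\sigma\subset Y$ be the image of its vertex set. There are a subdivision $L'$ of $L$ and a random map $g$ from the vertices of $L'$ to $Y$ such that, for each $j$-simplex $\sigma$ of $L$:
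\begin{enumerate}
\item the vertices of $L'$ in $\sigma$ are mapped within $C\sz{\bar\sigma}$ of $\bar\sigma$;
\item for every $N\geqslant0$ we have $\EE\sum_\tau\sz{g\tau}^N\leqslant C_N\sz{\bar\sigma}^j$, the sum being over the $j$-simplices $\tau\subset\sigma$ of $L'$ on which $g$ is injective.
\end{enumerate}
The constants do not depend on $L$ or on the map.
\end{lem}

\begin{proof}
Let $(x_i)$ be a maximal $s$-separated subset of $X$, and let $y_i\in Y$ be nearest to $x_i$. Take random labels, independent of $F$, for the $1$-Lipschitz functions $u_i=\min\{1,\max\{0,s+1-d(\cdot,x_i)\}\}$. Regard $F$ as a map on $L$, and put $g(p)=y_{\iota(F(p))}$. Then $d(g(p),F(p))\leqslant C+h(F(p))$, and (i) follows from (R1).

Let $L'$ be the edgewise subdivision of $L$ of order $M$. It cuts each $j$-simplex $\sigma$ into $M^j$ simplices $\tau$ of diameter at most $C/M$. So $\diam F(\tau)\leqslant C\sz{\bar\sigma}/M$, and we choose $M$ so large that all these bounds are at most $1$. If $p$ is a vertex of $\tau$, then $\sz{g\tau}\leqslant C(1+h(F(p)))$. Conditionally on $F$, Lemma~\ref{lem:round} and bounded geometry show that $g$ is injective on $\tau$ with probability at most $(C\sz{\bar\sigma}/M)^j$. By (R2), the expected contribution of $\tau$ is at most $C_N\sz{\bar\sigma}^jM^{-j}$. Summing over $\tau$ gives (ii).
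\end{proof}

\subsection{Removing the large simplices}
We shall use the usual cone homotopy. Let $R$ be an augmentation-preserving chain map from a subcomplex of $\Delta(Y)$ of dimension at most $m$ to $\Delta(Y)$. Choose a vertex $y_\sigma$ in each simplex, and define inductively
$$H_R\sigma=y_\sigma*(\sigma-R\sigma-H_R\partial\sigma),$$
where $*$ denotes the cone. Then $\partial H_R+H_R\partial=\mathrm{id}-R$. Every vertex of $H_R\sigma$ is a vertex of $\sigma$ or of $R\tau$ for some face $\tau\subseteq\sigma$, and
\begin{equation}\label{eq:cone}
|H_R\sigma|\leqslant C\Big(1+\sum_{\tau\subseteq\sigma}|R\tau|\Big).
\end{equation}

\begin{lem}\label{lem:reduce}
Let $1\leqslant k\leqslant m$. For each $D$ there are $D',C$ such that, for every $k$-chain $\beta$ in $Y$ with $D$-small boundary, there is a $D'$-small chain $\beta'$ in $Y$ with $\partial\beta'=\partial\beta$ and $|\beta'|\leqslant C\|\beta\|_k$.
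\end{lem}

\begin{proof}
We argue by induction, together with the following assertion.
\begin{itemize}
\item[$(*_j)$] There are $D_0,C,a$ and a chain map $R$ from the $j$-skeleton of $\Delta(Y)$ to itself, equal to the identity in degree $0$, such that each $R\sigma$ is $D_0$-small, has mass at most $C\sz\sigma^a$, and lies within $C\sz\sigma^a$ of $\sigma$.
\end{itemize}
The assertion $(*_0)$ is trivial. Assume $(*_{k-1})$. By \eqref{eq:cone} there is $N\geqslant k$ such that
\begin{equation}\label{eq:poly}
\|H_R\partial\zeta\|_k\leqslant C\|\zeta\|_N\qquad\text{for all $k$-chains $\zeta$ in $Y$.}
\end{equation}
We may assume $D\geqslant D_0$. In what follows, $C$ depends neither on $\beta$ nor on the threshold $T$ introduced below.

Apply Lemma~\ref{lem:subdiv} to the complex formed by the simplices of $\beta$ and their faces. Subdivision followed by $g$ is a random chain map $Q$, with $\EE\|Q\beta\|_{N+1}\leqslant C\|\beta\|_k$. Since $\partial\beta$ is $D$-small, the chains $Q\partial\beta$ and $H_Q\partial\beta$ are $D_1$-small for some $D_1$ independent of $\beta$. For the same reason, \eqref{eq:cone} gives $\EE|H_Q\partial\beta|\leqslant C|\beta|$. Fix an outcome with
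$$\|Q\beta\|_{N+1}+|H_Q\partial\beta|\leqslant C\|\beta\|_k.$$

Let $T\geqslant D_1$. Write $Q\beta=\beta_0+\zeta$, where $\zeta$ collects the simplices of diameter greater than $T$. Then $\|\zeta\|_N\leqslant CT^{-1}\|\beta\|_k$, and $\partial\zeta=Q\partial\beta-\partial\beta_0$ is $T$-small. Put
$$\beta_1=H_Q\partial\beta+\beta_0+H_R\partial\zeta,\qquad\beta_2=\zeta-H_R\partial\zeta.$$
We have $\partial\beta=\partial\beta_1+\partial\beta_2$. The chain $\beta_1$ is $D'$-small, where $D'$ depends on $T$ but not on $\beta$. The boundary $\partial\beta_2=R\partial\zeta$ is $D_0$-small, hence $D$-small. By \eqref{eq:poly},
$$|\beta_1|\leqslant C\|\beta\|_k\qquad\text{and}\qquad\|\beta_2\|_k\leqslant CT^{-1}\|\beta\|_k.$$
Fix $T$ with $CT^{-1}\leqslant\frac12$, and repeat the construction with $\beta_2$ in place of $\beta$. A non-zero chain has norm at least $1$, so the process stops. The sum of the successive chains $\beta_1$ is the required $\beta'$.

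It remains to prove $(*_k)$. For a $k$-simplex $\sigma$, the chain $\sigma-H_R\partial\sigma$ has the $D_0$-small boundary $R\partial\sigma$. By \eqref{eq:poly} and what we have just shown, $R\partial\sigma$ bounds a uniformly small chain of mass at most $C\sz\sigma^N$. Discard the connected components of this chain which contain no vertex of $R\partial\sigma$; they are cycles. What remains lies within $C\sz\sigma^N$ of $R\partial\sigma$, and we take it to be $R\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Assertion (i) follows from Lemmas~\ref{lem:whitney} and~\ref{lem:reduce}.

For (ii), use (i) to choose $D$ such that any two points $y,y'\in Y$ are joined by an edge path $[y,y']$ of length at most $C(1+d(y,y'))$. We take $[y,y]$ to be constant and $[y',y]$ to be the reverse of $[y,y']$.

Consider a loop of length $n\geqslant3$. Triangulate an $n$-gon $L$ by repeatedly bisecting its boundary arcs, and map its vertices to those of the loop. The $i$-th generation has $O(2^i)$ triangles, each with $\sz{\bar\sigma}=O(n2^{-i})$. Hence $\sum\sz{\bar\sigma}^2\leqslant Cn^2$. By Lemma~\ref{lem:subdiv} there is an outcome $g$ which is injective on at most $Cn^2$ boundary edges of $L'$ and satisfies
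$$\sum\sz{g\tau}^3\leqslant Cn^2,$$
the sum being over the triangles on which $g$ is injective.

Send each edge $pp'$ of $L'$ to $[g(p),g(p')]$. A triangle on which $g$ is not injective gives a loop of area zero. Each of the others gives a loop of length at most $C\sz{g\tau}$. The points $g(p)$ along a side of $L$ stay at bounded distance from the initial vertex of the corresponding edge of the given loop. Joining them to that vertex, we divide the annulus between the given loop and the image of $\partial L'$ into at most $Cn^2$ loops of bounded length, and loops of area zero.

For large $T$, the given loop is thus reduced by at most $Cn^2$ discs to loops whose lengths $n_i>T$ satisfy $\sum n_i^2\leqslant Cn^2/T\leqslant n^2/2$. By induction on $n$, it is null-homotopic and has area at most $2Cn^2$.
\end{proof}

\section{Non-distortion of lattices in products}\label{sec:product}

\subsection{Spectral gap and height}\label{ss:height}
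Let $\Gamma$ be a lattice in a compactly generated group $G=\prod G_i$. Let $X$, $o$ and $Y$ be as in the introduction, with $o$ fixed by $K=\prod K_i$. We write $|g|=d(o,g.o)$ and $h(g)=h(g.o)$, so that $h$ is a function on $\Gamma\backslash G/K$. Let $\mu$ be the invariant probability measure on $\Gamma\backslash G$, and let $\pi$ be the representation of $G$ on $L^2(\Gamma\backslash G)$ by right translations.

The group $G$ is unimodular; $\vol$ denotes a Haar measure and $\avg$ the average with respect to it. The set $\{g:|g|\leqslant s\}$ is covered by $Ce^{Cs}$ left translates of any given identity neighbourhood. In particular it has volume at most $Ce^{Cs}$ and contains at most $Ce^{Cs}$ elements of $\Gamma$.

Choose compact symmetric $K_i$-bi-invariant identity neighbourhoods $\Sigma_i\subset G_i$ whose interiors generate $G_i$. Put $A=\avg_{g\in\Sigma_1}\pi(g)$. If $G_1$ has a spectral gap, then $A$ has norm at most some $\theta\in(0,1)$ on the $K$-invariant functions of mean zero \cite[Appendix~G.4]{BHV}. The following consequence is due to Maucourant, see \cite[Theorem~5.3]{dlS}.

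\begin{lem}\label{lem:moment}
If $G_1$ has a spectral gap, then $f=e^{\delta h}$ lies in $L^2(\Gamma\backslash G)$ for some $\delta>0$.
\end{lem}

\begin{proof}
Let $\chi_s$ be the indicator function of $\{h>s\}$ and $v(s)$ its integral. Let $l=\sup_{g\in\Sigma_1}|g|$. Since $A\chi_s=1$ on $\{h>s+l\}$, we have
$$v(s+l)\leqslant\|A\chi_s\|^2\leqslant v(s)^2+\theta^2v(s).$$
As $v(s)$ tends to $0$, it does so exponentially fast.
\end{proof}

We keep the notation $f$, on $G$ as well as on $X$, and put $f_0=f-\int f\,\mathrm d\mu$. Moving a point of $X$ by a bounded distance changes $f$ by a bounded factor.

\subsection{Proof of non-distortion}
We prove the first assertion of Theorem~\ref{thm:product}. Take $K_1$ trivial and put $\Sigma=\Sigma_1\times\Sigma_2$. Let $X$ be the graph on $G/K$ in which $gK$ and $g'K$ are adjacent when $g^{-1}g'\in\Sigma$, and let $o=K$. Comparing Haar measures shows that $X$ has bounded geometry. By Proposition~\ref{prop:criterion}(i), it suffices to construct random $1$-simplices.

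Let $w_t$ be the product of the first $t$ terms of a sequence of independent uniform elements of $\Sigma_1$. We claim that
\begin{equation}\label{eq:return}
\EE f(gw_t)=A^tf(g)\leqslant C\big(1+\theta^te^{Ch(g)}\big)\qquad(g\in G,\ t\geqslant0).
\end{equation}
This is clear for $t=0$. Let $t\geqslant1$. After translating by $\Gamma$ we may assume $|g|=h(g)$. Since $\Sigma_2$ commutes with $G_1$,
$$A^tf(g)=\avg_{u\in\Sigma_1}A^{t-1}f(gu)\leqslant C\avg_{u\in\Sigma}A^{t-1}f(gu).$$
The fibres of $g\Sigma\to\Gamma\backslash G$ have at most $|\Gamma\cap g\Sigma^2g^{-1}|\leqslant Ce^{Ch(g)}$ elements. By the Cauchy--Schwarz inequality, the last average is at most $\int f\,\mathrm d\mu+Ce^{Ch(g)}\|A^{t-1}f_0\|$. This proves \eqref{eq:return}.

Consider an edge of $\Delta(Y)$. After translating, its endpoints are $o$ and $\gamma.o$, with $\gamma=(\gamma_1,\gamma_2)\in\Gamma$. Put $n=1+|\gamma|$. We need a random path between them with a fixed number $O(n)$ of steps, possibly stationary, such that $f$ has bounded expectation at each time.

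We first adjust the coordinate in $G_1$. By density there is a finite set $\Phi\subset\Gamma$ with $\Sigma_1^2\subset\pr_1(\Phi)\Sigma_1$. Write $\gamma_1=\sigma_1\cdots\sigma_n$ with $\sigma_j\in\Sigma_1$. Inductively we find $\lambda_0=1$ and $\lambda_j\in\lambda_{j-1}\Phi$ with $\sigma_1\cdots\sigma_j\in\pr_1(\lambda_j)\Sigma_1$. This gives a path of length $O(n)$ and bounded height from $o$ to $g_0.o$, where $g_0=(\gamma_1,\pr_2\lambda_n)$.

Now $g_0^{-1}\gamma\in\Sigma_2^J$ with $J=O(n)$. Choose $g_0,g_1,\dots,g_J=\gamma$ with $g_{j-1}^{-1}g_j\in\Sigma_2$. Then $h(g_j)=O(n)$, so there is $T=O(n)$ such that the right-hand side of \eqref{eq:return} is uniformly bounded for $t=T$ and all $g=g_j$. We continue the path along the images in $X$ of
$$g_0,\ g_0w_1,\ \dots,\ g_0w_T,\ g_1w_T,\ \dots,\ g_Jw_T,\ g_Jw_{T-1},\ \dots,\ g_J.$$
Consecutive points are equal or adjacent, because $w_T$ commutes with $G_2$. By \eqref{eq:return}, the expectation of $f$ is bounded on the first and last parts, since $h(g_0)$ and $h(g_J)$ are bounded. It is bounded on the middle part by the choice of $T$. Giving each step the same duration, we obtain (R1) and (R2). \qed

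\subsection{The spectral gap of twin building lattices}
If $\Gamma$ is irreducible, then $G_1$ is ergodic on $\Gamma\backslash G$, so property (T) for $G_1$ gives a spectral gap. The next lemma therefore completes the proof of Theorem~\ref{thm:product}.

\begin{lem}\label{lem:twingap}
Let $\Gamma<G_+\times G_-$ be a twin building lattice, and let $K_\pm$ be the stabilizers of two opposite chambers $c_\pm$. Then both factors have a spectral gap.
\end{lem}

\begin{proof}
By symmetry we consider $G_+$. Let $(W,S)$ be the Coxeter system and $\ell$ its length function. The codistance $\delta^*$ identifies $\Gamma\backslash G/K$ with $W$. For $s\in S$, let $E_s$ be the operator on $L^2(W,\mu)$ which averages over $s$-panels of $X_+$. It is the orthogonal projection onto the vectors fixed by the stabilizer of the $s$-panel of $c_+$. Let $q_s+1$ be the size of that panel. If $\ell(sw)>\ell(w)$, the twinning axioms give
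$$E_su(w)=E_su(sw)=\frac{q_su(w)+u(sw)}{q_s+1}.$$
Self-adjointness yields $\mu(sw)=\mu(w)/q_s$. Hence $\mu(w'w)=\mu(w')\mu(w)/\mu(1)$ whenever $\ell(w'w)=\ell(w')+\ell(w)$.

For each $w\neq1$ choose a parent $w^-=sw$ of smaller length. This makes $W$ a rooted tree, in which each vertex has at most $|S|$ children, all of smaller measure. By the last formula, $w$ and its descendants have total measure at most $\mu(w)/\mu(1)$.

Let $u\in L^2(W,\mu)$ have mean zero and put $v=u-u(1)$. We telescope $|v|^2$ along the tree and apply the Cauchy--Schwarz inequality:
$$\|v\|^2\leqslant\frac1{\mu(1)}\sum_{w\neq1}\big||v(w)|^2-|v(w^-)|^2\big|\,\mu(w)\leqslant C\|v\|\Big(\sum_{w\neq1}|u(w)-u(w^-)|^2\mu(w)\Big)^{1/2}.$$
Since $E_su$ takes the same value at $w$ and $sw$, the last sum is at most $2\sum_s\|u-E_su\|^2$. Thus
$$\|u\|^2\leqslant\|v\|^2\leqslant C\sum_{s\in S}\|u-E_su\|^2.$$
If $G_+$ had almost invariant vectors among the $K_-$-invariant functions of mean zero, their averages over $K_+$ would contradict this inequality.
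\end{proof}

\section{Non-distortion below the rank}\label{sec:rank}

We now work under the hypotheses of Theorem~\ref{thm:rank}, with $r\geqslant2$ and with the notation of \S\ref{ss:height}. In a building factor, the base point is the barycentre of the chamber fixed by $K_i$. Put $O_i=\{g\in G_i:|g|\leqslant1\}$ in case (L) and $O_i=K_i$ in case (B). Then $O=\prod O_i$ is a compact symmetric $K$-bi-invariant identity neighbourhood.

\subsection{Averages over small sets}

\begin{lem}\label{lem:decay}
We have $|\langle\pi(g)f_0,f_0\rangle|\leqslant Ce^{-\eps|g|}$ for all $g\in G$.
\end{lem}

\begin{proof}
Let $\mathcal H$ be the space of $K$-invariant functions of mean zero, and let $A_g$ be the compression of $\pi(g)$ to $\mathcal H$. If $g=(g_i)$, then $A_g$ is the product of the contractions $A_{g_i}$. So it suffices to prove $\|A_g\|\leqslant Ce^{-\eps|g|}$ for $g$ in a single factor $G_i$.

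In case (L) this is classical: in a unitary representation of $G_i$ without almost invariant vectors, the coefficients of $K_i$-invariant unit vectors decay at a uniform exponential rate, see \cite[\S3]{KM}.

In case (B), the operator $A_g$ averages over the chambers at a fixed Weyl distance $w$. It equals $A_{s_1}\cdots A_{s_l}$ for any reduced expression $w=s_1\cdots s_l$. Here $A_s=E_s-q_s^{-1}(1-E_s)$, where $E_s$ is the projection which averages over $s$-panels, and $q_s\geqslant2$. Thus
\begin{equation}\label{eq:hecke}
\|u\|^2-\|A_su\|^2\geqslant\tfrac34\|u-E_su\|^2,\qquad\|u-A_su\|\leqslant2\|u-E_su\|.
\end{equation}
The proper parabolic subgroups of an irreducible affine Weyl group are finite. So there is $l$ such that every reduced word of length $l$ contains all generators. Suppose that $\|A_{s_1}\cdots A_{s_l}u_n\|\to1$ for such a word and some unit vectors $u_n\in\mathcal H$. Applying \eqref{eq:hecke} to one letter after another, we get $u_n-E_su_n\to0$ for every $s$. The corresponding panel stabilizers are open and generate $G_i$, so the $u_n$ are almost invariant. This contradicts the spectral gap. Hence each of these finitely many products has norm less than $1$. We conclude by cutting a reduced word into blocks of length $l$.
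\end{proof}

\begin{lem}\label{lem:average}
For every Borel set $U\subset O^2$ of positive volume and every $a\in G$,
$$\avg_{v,u\in U}f(vua)\leqslant C\big(1+\vol(U)^{-1}e^{-\eps|a|}\big).$$
\end{lem}

\begin{proof}
We have $\vol(KaO)\geqslant C^{-1}e^{\eps|a|}$, as one checks in each factor. In case (L) this follows from the integration formula for the Cartan decomposition. In case (B) there are at least $2^{\ell(w)}$ chambers at Weyl distance $w$ from a given one.

Let $k\in K$ be Haar random, $z\in X$ and $s\geqslant0$. For every $g\in KaO$,
$$\mathbb P\big(d(ka.o,z)\leqslant s\big)\leqslant\mathbb P\big(d(kg.o,z)\leqslant s+C\big).$$
The integral of the right-hand side over $g\in G$ is at most $Ce^{Cs}$. So the left-hand side is at most $Ce^{Cs-\eps|a|}$. Taking for $s$ a small multiple of $|a|$, we see that for each $\eps_0>0$ there is $\eps_1>0$ with
\begin{equation}\label{eq:spread}
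\sup_{z\in X}\int_Ke^{-\eps_0d(ka.o,z)}\,\mathrm dk\leqslant Ce^{-\eps_1|a|}.
\end{equation}

Put $\psi=\avg_{u\in U}\pi(ua)f_0$, and let $\eps_0$ be the exponent in Lemma~\ref{lem:decay}. Then
$$\|\psi\|^2\leqslant C\avg_{u,u'\in U}e^{-\eps_0d(ua.o,u'a.o)}\leqslant\frac C{\vol(U)}\sup_z\int_{O^2}e^{-\eps_0d(ua.o,z)}\,\mathrm du\leqslant\frac{Ce^{-\eps_1|a|}}{\vol(U)}.$$
The last step uses \eqref{eq:spread} and $O^2K=O^2$. The average in the statement equals $\int f\,\mathrm d\mu+\avg_{v\in U}\psi(v)$. Since $O^2\to\Gamma\backslash G$ has fibres of bounded size, the second term is at most $C\vol(U)^{-1/2}\|\psi\|$.
\end{proof}

\subsection{Simplices in the building at infinity}
With the angular metric $\angle$, the boundary $\partial X$ is a spherical building of dimension $r-1$, and a CAT(1) space. Let $\typ$ be the $G$-invariant, $1$-Lipschitz map from $\partial X$ to the model chamber. Let $\opp$ be the opposition involution of that chamber. Looking in an apartment containing $\xi$ and $\eta$, we see that
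\begin{equation}\label{eq:opp}
\angle(\xi,\eta)\leqslant\pi-d(\opp\typ\xi,\typ\eta).
\end{equation}
Let $\Delta$ be the $(r-1)$-skeleton of $\Delta(Y)$.

\begin{lem}\label{lem:omega}
To each family $c=(c_\sigma)$ of chambers of $\partial X$, indexed by the simplices of $\Delta$, one can associate a map $\Omega_c:\Delta\to\partial X$ such that:
\begin{enumerate}
\item $\Omega_c$ is Lipschitz on each simplex, with a constant depending only on $X$;
\item for $p\in\sigma$, the point $\Omega_c(p)$ is a Borel function of $(c_\tau)_{\tau\subseteq\sigma}$;
\item $\Omega_{g.c}=g.\Omega_c$ for all $g\in G$.
\end{enumerate}
\end{lem}

\begin{proof}
Send a vertex $y$ to the point of some fixed type in $c_y$. Let $\sigma$ have dimension $j$, with $1\leqslant j\leqslant r-1$, and suppose that $\Omega_c$ has been defined on $\partial\sigma$.

The set $Z=\typ\Omega_c(\partial\sigma)$ is a uniformly Lipschitz image of a complex of dimension at most $r-2$, inside a chamber of dimension $r-1$. Its $2\eta$-neighbourhood therefore has volume $O(\eta)$, and misses a point for some $\eta>0$ depending only on $j$ and $X$. Fix once and for all an ordered finite $\eta$-dense subset of the model chamber. Let $z$ be its first point with $d(z,Z)\geqslant\eta$, and let $\xi\in c_\sigma$ be the point of type $\opp z$. By \eqref{eq:opp}, the set $\Omega_c(\partial\sigma)$ lies within $\pi-\eta$ of $\xi$.

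Send the segment from the barycentre of $\sigma$ to $p\in\partial\sigma$ onto the geodesic from $\xi$ to $\Omega_c(p)$, at constant speed. By CAT(1) comparison, the geodesic contraction of a ball of radius $\pi-\eta$ is Lipschitz with a constant depending only on $\eta$. This gives (i). Assertions (ii) and (iii) hold by construction, since $Z$ is unchanged when $c$ is replaced by $g.c$.
\end{proof}

\subsection{Construction of random simplices}

\begin{prop}\label{prop:simplices}
The pair $(X,Y)$ admits random $(r-1)$-simplices.
\end{prop}

\begin{proof}
Let $\nu$ be the law of $k.c_0$, where $c_0$ is a fixed chamber of $\partial X$ and $k\in K$ is Haar random. Then
\begin{equation}\label{eq:quasi}
u.\nu\leqslant C\nu\qquad\text{for all }u\in O^2.
\end{equation}
Indeed, $\nu$ is a product measure. Its factors of kind (B) are $O_i$-invariant, and those of kind (L) are smooth positive measures on flag manifolds.

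For each $y\in Y$ choose $\gamma_y\in\Gamma$ with $\gamma_y.o=y$. For each simplex $\sigma$ choose a vertex $y(\sigma)$. Let the chambers $c_\sigma$ be independent, with laws $\gamma_{y(\sigma)}.\nu$.

We need three deterministic maps on $\Delta$. First, geodesic coning, one skeleton at a time, gives a map $b:\Delta\to X$ which fixes $Y$, is $C\sz\sigma$-Lipschitz on $\sigma$, and sends $\sigma$ into the convex hull of its vertices. Next, write $p_y$ for the barycentric coordinates of $p\in\Delta$. Let $\kappa(p)$ be the point whose coordinates are proportional to $\max\{0,p_y-\frac1{2r}\}$. These numbers have sum at least $\frac12$, so $\kappa$ is uniformly Lipschitz on simplices. Finally, put
$$\rho(p)=\sum_{y,y'}p_yp_{y'}d(y,y').$$
This function vanishes at the vertices. On $\sigma$ it is $C\sz\sigma$-Lipschitz and at most $\sz\sigma$. Moreover, if $\tau$ is the smallest simplex containing $\kappa(p)$, then
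\begin{equation}\label{eq:scale}
\diam\tau\leqslant4r^2\rho(p).
\end{equation}

Let $\ray(x,\xi,t)$ be the point at distance $t$ from $x$ on the ray towards $\xi\in\partial X$. The CAT(0) inequality gives
\begin{equation}\label{eq:ray}
d\big(\ray(x,\xi,t),\ray(x',\xi',t')\big)\leqslant d(x,x')+|t-t'|+t\,\angle(\xi,\xi').
\end{equation}
For a constant $\Lambda$ to be chosen, define
$$F(p)=\ray\big(b(\kappa p),\ \Omega_c(\kappa p),\ \Lambda\rho(p)\big).$$
Condition (R1) follows from \eqref{eq:ray} and Lemma~\ref{lem:omega}(i).

We turn to (R2); the constants below do not depend on $\Lambda$. Fix $p$, write $\rho=\rho(p)$ and $x=b(\kappa p)$, and let $\tau$ be as in \eqref{eq:scale}. The point $F(p)$ is a function $z(c)$ of the fewer than $2^r$ chambers indexed by the faces of $\tau$. From now on $c$ denotes this finite family. Choose $g_x\in G$ with $d(g_x.o,x)\leqslant C$, and let $E=\{g_x\}\cup\{\gamma_y:y\in\tau\}$. Since $f$ is $\Gamma$-invariant, we may translate the whole configuration and assume that $\gamma_y=1$ for one vertex $y$ of $\tau$. By \eqref{eq:scale}, we then have $|g|\leqslant C(1+\rho)$ for all $g\in E$. Consider the symmetric set
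$$U=\bigcap_{g\in E}gO^2g^{-1}\subset O^2.$$

Each of the at most $r+1$ sets $Og$, with $g\in E$, is covered by $e^{C(1+\rho)}$ left translates of $O$. By the pigeonhole principle there is a Borel set $V\subset O$ of volume at least $e^{-C(1+\rho)}$ such that each $Vg$ lies in a single translate. Then $V^{-1}V\subset U$, so
\begin{equation}\label{eq:volU}
\vol(U)\geqslant e^{-C(1+\rho)}.
\end{equation}

Let $u\in U$. By \eqref{eq:quasi}, the laws of $c$ and $u.c$ are each at most $C$ times the other. Also $d(u.x,x)\leqslant C$, so Lemma~\ref{lem:omega}(iii) and \eqref{eq:ray} give $d(z(u.c),u.z(c))\leqslant C$. Applying both facts twice, we obtain for all $u,v\in U$
$$\EE f(z(c))\leqslant C\,\EE f(z(vu.c))\leqslant C\,\EE f(vu.z(c)).$$
We average this over $u$ and $v$. For each $c$, the point $z(c)$ is at bounded distance from some $a.o$, and $|a|\geqslant\Lambda\rho-C(1+\rho)$. By Fubini's theorem, Lemma~\ref{lem:average} and \eqref{eq:volU},
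$$\EE f(F(p))\leqslant C\big(1+e^{C(1+\rho)-\eps\Lambda\rho}\big).$$
For $\Lambda\geqslant C/\eps$, this is bounded independently of $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
The space $X$ is proper and cocompact, hence of bounded geometry. Symmetric spaces of non-compact type, Euclidean buildings and their finite products have finite Nagata dimension \cite{LS}. The first assertion thus follows from Propositions~\ref{prop:simplices} and~\ref{prop:criterion}(i). For the second, note that $\Gamma$ acts properly and cocompactly on the complex of Proposition~\ref{prop:criterion}(ii).
\end{proof}

\subsection{Affine twin building lattices and arithmetic groups}
We first observe that a lattice in $G$ which is undistorted up to dimension $m$ is of type $FP_m$. Indeed, since $X$ is CAT(0), every $D$-small reduced cycle bounds a chain in $X$ which is $D_1$-small, with $D_1$ independent of the cycle. So every $D$-small reduced cycle in $Y$ of dimension less than $m$ bounds a $D'$-small chain in $Y$. This is Brown's criterion \cite{Br} for the filtration of $\Delta(Y)$ by diameter.

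\begin{proof}[Proof of Theorem~\ref{thm:twin}(i)]
Both $G_\pm$ are of kind (B), and $r=2d$. By Lemma~\ref{lem:twingap} and Theorem~\ref{thm:rank}, the lattice $\Gamma$ is undistorted up to dimension $2d-1$. On the other hand, $\Gamma$ is non-uniform, so it acts on the contractible $2d$-dimensional complex $X_+\times X_-$ with finite stabilizers of unbounded order. Such a group is not of type $FP_{2d}$ \cite{Ga}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:arith}]
The groups $G_v=\mathbf G(\KK_v)$ are non-compact. They are of kind (L) or, by Bruhat--Tits theory, of kind (B). The group $\Gamma=\mathbf G(\mathcal O_\cS)$ is a lattice in their product, and strong approximation holds with respect to each place $v$; see \cite[I.3.2 and II.6]{Ma}. We check the spectral gap.

If $\KK$ is a number field, Clozel's theorem \cite{Cl} shows that $G_v$ has no almost invariant vectors of mean zero in $L^2(\mathbf G(\KK)\backslash\mathbf G(\mathbb A))$. By strong approximation, this representation contains $L^2(\Gamma\backslash G)$.

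If $\KK$ is a function field, then $M=\prod_{w\neq v}K_w$ is open in $\prod_{w\neq v}G_w$, and $\Gamma$ projects densely to the latter group. Hence $\Gamma\backslash G/M=\Gamma_v\backslash G_v$, where the lattice $\Gamma_v$ is the projection of $\Gamma\cap(G_v\times M)$. Bekka and Lubotzky \cite[Theorem~1]{BL} proved that, for any lattice in a simple algebraic group over a local field, the functions of mean zero on the quotient contain no almost invariant vectors.

So Theorem~\ref{thm:rank} applies in both cases. In positive characteristic $\Gamma$ is not of type $FP_r$ \cite{BW}, which gives the last assertion.
\end{proof}

\section{Distortion of non-affine twin building lattices}\label{sec:nonaffine}

Let $W$ be infinite, irreducible and not affine. We use the CAT(0) Davis realizations of $X_\pm$, and identify chambers with their centres. Put $X=X_+\times X_-$, and let $Y$ be the set of pairs of opposite chambers, which is a $\Gamma$-orbit. Since $\Gamma$ is undistorted, Theorem~\ref{thm:twin}(ii) follows from the next statement. For the assertion on the Dehn function, note that a van Kampen diagram yields a small chain whose mass is at most proportional to its area.

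\begin{prop}\label{prop:cubic}
There are $D$ and $D$-small loops $\alpha_N$ in $Y$ with $4N$ edges, where $N$ runs over the multiples of $|S|$, such that:
\begin{enumerate}
\item $\alpha_N$ bounds a $D$-small chain of mass $O(N^2)$ in $X$;
\item for each $D'$ there is $c>0$ such that, for large $N$, every $D'$-small chain in $Y$ with boundary $\alpha_N$ has mass at least $cN^3$.
\end{enumerate}
\end{prop}

\subsection{The loops}
Write $S=\{s_1,\dots,s_l\}$ and $w=s_1\cdots s_l$. We use two facts. First, all the words $(s_1\cdots s_l)^n$ are reduced \cite{Sp}. Second, an automorphism of $X_\pm$ which stabilizes an apartment and acts on it as a Coxeter element has a \textbf{contracting} axis \cite[\S\S4--5]{CF}. This means that balls disjoint from the axis have projections on it of bounded diameter. Rays contained in the axis are then contracting as well \cite[\S3]{BF}. We scale the metric so that $w$ has translation length $l$.

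Fix a chamber $x\in X_+$, and consider the infinite galleries of type $(s_1\cdots s_l)^\infty$ starting at $x$. They are minimal, and by thickness there are uncountably many of them. The compact stabilizer of $x$ in $G_+$ permutes them transitively, since it does so on their initial segments of each length. So each of them stays at bounded distance from a contracting ray, with matching parameters. Two distinct such galleries differ at all large times. By local finiteness, only countably many stay at bounded distance from a given one.

We may therefore choose two of them, $(x(a))_{a\geqslant0}$ and $(x(-a))_{a\geqslant0}$, whose rays $\xi_1$ and $\xi_2$ are not asymptotic. In the same way we choose $(y(b))_{b\in\mathbf Z}$ in $X_-$, with $y(0)=y$, using the type $(s_l\cdots s_1)^\infty$.

Given $N=nl$, move the second configuration by an element of $G_-$ so that $\delta^*(x,y)=w^n$. By the twinning axioms, for $|a|+|b|\leqslant N$ the codistance $\delta^*(x(a),y(b))$ is obtained from $(s_1\cdots s_l)^n$ by deleting the first $|a|$ and the last $|b|$ letters. Hence the pairs
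$$\big(x(a),y(b)\big),\qquad|a|+|b|=N,$$
form a loop $\alpha_N$ in $Y$. The pairs with $|a|+|b|\leqslant N$ provide the filling in (i).

\subsection{The lower bound}
Passing to an adjacent chamber changes the length of a codistance by at most one. So we can fix $\eta\in(0,\frac1{10})$ such that, for large $N$,
\begin{equation}\label{eq:hole}
\text{no $(z_+,z_-)\in Y$ satisfies both $d(z_+,x)\leqslant8\eta N$ and $d(z_-,y)\leqslant8\eta N$.}
\end{equation}

Let $p_i:X_+\to[0,\infty)$ be the parameter of the nearest point on $\xi_i$. The function $\varphi=p_1-p_2$ is $2$-Lipschitz. On balls disjoint from $Z=\xi_1\cup\xi_2$, its oscillation is at most some constant $B$. The two rays diverge linearly. Apart from a bounded initial part, $\xi_1([0,s])$ is therefore covered by $O(\log(2+s))$ balls disjoint from $\xi_2$, and conversely. It follows that
\begin{equation}\label{eq:log}
\varphi(\xi_1(s))=s+O(\log(2+s)),\qquad\varphi(\xi_2(s))=-s+O(\log(2+s)).
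\end{equation}

Put $M=4B/\eta$ and
$$\varphi_+(z)=\min\big\{\varphi(z')+\tfrac MN\,d(z,z')\ :\ d(z,z')\leqslant\tfrac12\eta N\big\}.$$
Then $|\varphi_+-\varphi|\leqslant\eta N$. The function $\varphi_+$ is $2$-Lipschitz: a competitor $z'$ for $z_1$ can be moved by at most $d(z_1,z_2)$ towards $z_2$, so as to come within $d(z_1,z')$ of $z_2$. Moreover, for $N$ large in terms of $D'$,
\begin{equation}\label{eq:flat}
\text{if $d(z,Z)>\eta N$, then $\varphi_+$ is $\tfrac MN$-Lipschitz on the ball of radius $D'$ about $z$.}
\end{equation}
Indeed, $\varphi$ oscillates by at most $B$ on the ball of radius $\eta N$ about $z$. So for $z_1$ within $D'$ of $z$, the minimum defining $\varphi_+(z_1)$ is attained within $\frac14\eta N$ of $z_1$. The minimizer is then a competitor for every other point within $D'$ of $z$.

Define $\varphi_-$ on $X_-$ in the same way, and let $\Phi=(\varphi_+,\varphi_-):X\to\mathbf R^2$. We apply $\Phi$ to chains by extending it affinely over simplices. By \eqref{eq:log}, the vertex $(x(a),y(b))$ of $\alpha_N$ is sent to $(a,b)$, up to an error of $\eta N+O(\log N)$ in each coordinate. Hence, for large $N$, the loop $\Phi(\alpha_N)$ winds once around each point of the square $P=[-\eta N,\eta N]^2$. If $\beta$ is a $D'$-small chain in $Y$ with boundary $\alpha_N$, the images of its triangles must cover $P$.

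Take a triangle whose image meets $P$, and one of its vertices $(z_+,z_-)$. For large $N$ we have $|\varphi(z_+)|\leqslant3\eta N$. If $z_+$ is within $\eta N$ of a point $\xi_i(s)$, then \eqref{eq:log} gives $s\leqslant6\eta N$, so that $d(z_+,x)\leqslant8\eta N$. The same holds for $z_-$. By \eqref{eq:hole}, at least one of $z_+$ and $z_-$ satisfies the hypothesis of \eqref{eq:flat}. The image of the triangle thus lies in a rectangle with sides $2D'$ and $MD'/N$. Comparing areas,
$$|\beta|\cdot\frac{2MD'^2}N\geqslant4\eta^2N^2.$$
This proves Proposition~\ref{prop:cubic}(ii). \qed

\appendix
\section{Integrability}

Rigidity theorems for lattices in products, such as those of \cite{Sh}, often assume finite generation and square-integrability. For the lattices of Theorem~\ref{thm:product} both are automatic. The deduction follows \cite[\S2]{Sh}, \cite[Appendix~A]{CR} and \cite[\S5]{dlS}. Given a Borel fundamental domain $\mathcal F$ for $\Gamma\backslash G$, define $\alpha:\mathcal F\times G\to\Gamma$ by $xg\in\alpha(x,g)\mathcal F$. Let $|\cdot|_\Gamma$ be a word length on $\Gamma$.

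\begin{cor}
Under the hypotheses of Theorem~\ref{thm:product}, there are $\mathcal F$ and $\eps>0$ such that $\int_{\mathcal F}e^{\eps|\alpha(x,g)|_\Gamma}\,\mathrm dx<\infty$ for all $g\in G$.
\end{cor}

\begin{proof}
Choose $\mathcal F$ inside the Borel set $\{x\in G:|x|=h(x)\}$, which meets every coset $\Gamma x$. For $x\in\mathcal F$, both $o$ and $\alpha(x,g).o$ lie within $h(x)+|g|$ of $xg.o$. By Theorem~\ref{thm:product} we get $|\alpha(x,g)|_\Gamma\leqslant C(1+h(x)+|g|)$, and Lemma~\ref{lem:moment} applies.
\end{proof}

\end{document}
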